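\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=2.5cm,right=2.5cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\Hd}{\mathbb H^d}
\newcommand{\Mk}{\mathbb M^d_\kappa}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\dd}{\mathrm d}
\newcommand{\bx}{\mathbf x}
\newcommand{\bu}{\mathbf u}
\newcommand{\origin}{\mathbf o}
\newcommand{\sV}{\mathsf V}
\newcommand{\sS}{\mathsf S}
\newcommand{\sB}{\mathsf B}
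\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\Ch}{Ch}

\title{\textsc{Face volume densities of Poisson--Voronoi tessellations in Riemannian manifolds and the extremality of hyperbolic space}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We compute, for every $k\in\{0,\ldots,d-1\}$ and every intensity $\lambda>0$, the local $k$-volume density of the Poisson--Voronoi tessellation of an arbitrary complete $d$-dimensional Riemannian manifold. Nothing is assumed about curvature, topology or injectivity radius. The formula of D'Achille and Th\"ale for hyperbolic space is a special case, and we prove that this case is extremal. If $\Ric\geq-(d-1)$, then every density is at most its hyperbolic value, and equality at one point, for one $k$ and one $\lambda$, forces the manifold to be $\Hd$. The same holds for Euclidean space and the sphere, with a stability estimate of optimal order. We also treat ideal Poisson--Voronoi tessellations in variable curvature, and extend the Budzinski--Curien--Petri bound on Cheeger constants to all closed manifolds of large volume with $\Ric\geq-(d-1)$.\\[0.4cm]
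\noindent\textbf{Keywords:} Blaschke--Petkantschin formula; comparison geometry; ideal Poisson--Voronoi tessellation (IPVT); Poisson--Voronoi tessellation; Ricci curvature\\
\noindent\textbf{MSC (2020):} 52A39, 53C20, 53C65, 60D05, 60G55
\end{abstract}

\section{Introduction and main results}

\paragraph{Poisson--Voronoi tessellations in constant curvature.}
The mean $k$-dimensional volume of the $k$-faces, per unit volume of space, is one of the basic characteristics of a random tessellation. For the Poisson--Voronoi tessellation of $\R^d$ it is classical, see \cite{Moller,SW}. In hyperbolic space $\Hd$, Isokawa \cite{Iso2,Iso3} treated $d=2$ and $d=3$, and Godland, Kabluchko and Th\"ale \cite{GKT} found the mean numbers of faces in all dimensions. The volume densities were determined recently by D'Achille and Th\"ale \cite[Theorem 1.1]{DT}. With $q=d-k$, their result reads
\begin{equation}\label{eq:DT}
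D_{d,k}(\lambda)=\frac{\lambda^{q+1}}{(q+1)!}\,A_{d,q}\int_0^\infty e^{-\lambda b_{-1}(r)}\sinh^{(d-1)(q+1)}(r)\,\dd r .
\end{equation}
Here $\lambda$ is the intensity, $b_{-1}(r)$ is the volume of a ball of radius $r$ in $\Hd$, and
\[
A_{d,q}=\frac{\omega_{d(q+1)-q}\,\omega_{d+1}^q\,\omega_{d-q+1}}{\omega_{d(q+1)-q+1}},\qquad \omega_m=\frac{2\pi^{m/2}}{\Gamma(m/2)} .
\]
Laguerre tessellations and sections in constant curvature have since been studied in \cite{GS,Spanos}.

\paragraph{Poisson--Voronoi tessellations and Blaschke--Petkantschin formulas in variable curvature.}
The closest work on general manifolds is that of Calka, Chapron and Enriquez \cite{CCE}, see also \cite{Chapron}. Under additional geometric assumptions, they use Blaschke--Petkantschin formulas for circumscribed balls to obtain high-intensity asymptotics for the mean number of vertices of a cell and of its sections. In another direction, Rosen \cite{Rosen} has extended the spherical Blaschke--Petkantschin formula to homothets of a hypersurface in $\R^d$, which gives the vertex intensity in normed spaces.

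We give an exact formula for all face dimensions, at every fixed intensity, on every complete manifold. At fixed intensity the relevant balls need not be small, so cut loci cannot be ignored and bisectors need not be smooth. We keep the double coarea argument of \cite{DT} and add a covering estimate that removes the singularities.

We then show that \eqref{eq:DT} is the maximum of the density over all manifolds with $\Ric\geq-(d-1)$. A term-by-term comparison does not give this. A lower curvature bound makes spheres smaller, but it also makes empty balls more likely, and it leaves the directions of the nearest nuclei non-uniform. We handle the first two effects together by comparing balls of equal volume, and the third by the Alexandrov--Fenchel inequality.

\paragraph{Ideal Poisson--Voronoi tessellations.}
As $\lambda\downarrow0$, the tessellation of $\Hd$ converges to the ideal Poisson--Voronoi tessellation (IPVT) of \cite{IPVT}. Ideal tessellations of other spaces are studied in \cite{DK,DRW,FMW}. Budzinski, Curien and Petri \cite{BCP} used the limiting edge density $2/\pi$ in $\HH^2$ to bound Cheeger constants of hyperbolic surfaces of large genus. In Section~\ref{sec:appl} we carry the formula and the comparison over to the ideal regime, and we remove the restrictions to dimension two and to constant curvature from their bound.

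\paragraph{Formulation of the main results.}
Throughout, $M$ is a smooth, connected, complete Riemannian manifold without boundary, of dimension $d\geq2$. We write $\cH^m$ for $m$-dimensional Hausdorff measure, take $k\in\{0,\ldots,d-1\}$, and put $q=d-k$. Let $\eta_\lambda$ be a Poisson process on $M$ with intensity measure $\lambda\cH^d$. The $k$-skeleton of its Voronoi tessellation is
\[
\Sk_k=\{y\in M:\ \text{at least $q+1$ points of $\eta_\lambda$ are nearest to $y$}\}.
\]
In $\R^d$ and $\Hd$ this is almost surely the union of the $k$-faces.

Let $S_yM$ be the unit tangent sphere at $y$, with surface measure $\sigma_y$. For $u\in S_yM$, let $c(y,u)\in(0,\infty]$ be the time up to which $r\mapsto\exp_y(ru)$ minimizes distance. Let $\Jac_y(r,u)$ be the Jacobian of geodesic polar coordinates, and put
\[
\theta_y(r,u)=\Jac_y(r,u)\,\mathbf 1\{r<c(y,u)\},\qquad
s_y(r)=\int_{S_yM}\theta_y(r,u)\,\sigma_y(\dd u),\qquad
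b_y(r)=\int_0^rs_y(t)\,\dd t .
\]
Thus $b_y(r)$ is the volume of the ball $B(y,r)$. We call $M$ \emph{harmonic about $y$} if $\theta_y(r,u)$ does not depend on $u$. Finally, $\Delta_q(\bu)$ is the $q$-volume of the Euclidean simplex with vertices $\bu=(u_0,\ldots,u_q)$.

\begin{theorem}[\textsc{Face volume densities in Riemannian manifolds}]\label{thm:formula}
For every $\lambda>0$ and every Borel set $W\subset M$,
\[
\EE\,\cH^k(\Sk_k\cap W)=\int_WD^M_k(y,\lambda)\,\cH^d(\dd y)
\]
as an identity in $[0,\infty]$, where
\begin{equation}\label{eq:formula}
D^M_k(y,\lambda)=\frac{\lambda^{q+1}}{q+1}\int_0^\infty e^{-\lambda b_y(r)}\int_{(S_yM)^{q+1}}\Delta_q(\bu)\prod_{i=0}^q\theta_y(r,u_i)\,\sigma_y^{q+1}(\dd\bu)\,\dd r .
\end{equation}
Moreover, for every $y\in M$,
\begin{equation}\label{eq:radial}
D^M_k(y,\lambda)\leq\frac{\lambda^{q+1}}{(q+1)!}\,A_{d,q}\int_0^\infty e^{-\lambda b_y(r)}\Big(\frac{s_y(r)}{\omega_d}\Big)^{q+1}\dd r .
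\end{equation}
When the right-hand side is finite, equality holds if and only if $M$ is harmonic about $y$.
\end{theorem}

For $M=\Hd$ we have $\theta_y(r,u)=\sinh^{d-1}r$ and recover \eqref{eq:DT}. The last assertion identifies the manifolds for which the one-dimensional integral of \cite{DT}, written with their own sphere areas, still gives the density. They include all rank one symmetric spaces and all Damek--Ricci spaces.

Let $\Mk$ be the simply connected space form of curvature $\kappa\in\R$, and let $r_\kappa\in(0,\infty]$ be its diameter. Its spheres and balls have volumes $s_\kappa=\omega_d\sn_\kappa^{d-1}$ and $b_\kappa(r)=\int_0^rs_\kappa$, where $\sn_\kappa''+\kappa\sn_\kappa=0$, $\sn_\kappa(0)=0$ and $\sn_\kappa'(0)=1$. Its densities are
\[
D^\kappa_{d,k}(\lambda)=\frac{\lambda^{q+1}}{(q+1)!}\,A_{d,q}\int_0^{r_\kappa}e^{-\lambda b_\kappa(r)}\sn_\kappa^{(d-1)(q+1)}(r)\,\dd r ,
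\]
so that $D^{-1}_{d,k}(\lambda)=D_{d,k}(\lambda)$.

\begin{theorem}[\textsc{Sharp comparison under a Ricci bound}]\label{thm:comparison}
Suppose that $\Ric\geq(d-1)\kappa$. Then, for all $y\in M$, $k\in\{0,\ldots,d-1\}$ and $\lambda>0$,
\begin{equation}\label{eq:comparison}
D^M_k(y,\lambda)\leq D^\kappa_{d,k}(\lambda).
\end{equation}
If equality holds for a single triple $(y,k,\lambda)$, then $M$ is isometric to $\Mk$. More precisely, for each $R\in(0,r_\kappa)$ there is $c=c(d,\kappa,\lambda,R)>0$ such that
\begin{equation}\label{eq:stability}
1-\frac{D^M_k(y,\lambda)}{D^\kappa_{d,k}(\lambda)}\ \geq\ c\,\Big(1-\frac{b_y(R)}{b_\kappa(R)}\Big).
\end{equation}
\end{theorem}

\begin{remark}
The theorem needs no lower bound on volume or injectivity radius. For instance, every complete hyperbolic manifold other than $\Hd$ has strictly smaller densities than $\Hd$ at every point. The order in \eqref{eq:stability} is optimal: for $\kappa=-1$ and $M=\mathbb M^d_{-1+\eps}$, both sides are of order $\eps$, by scaling. Proposition~\ref{prop:limits} shows that Ricci curvature cannot in general be replaced by scalar curvature, and that the reverse of \eqref{eq:comparison} fails under an upper bound on sectional curvature. We do not address the \emph{number} of $k$-faces for $k\geq1$.
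\end{remark}

\section{Applications to the IPVT and further consequences}\label{sec:appl}

For a probability measure $\mu$ on the unit sphere of a $d$-dimensional Euclidean space, put
\[
m_q(\mu)=\int\Delta_q(\bu)\,\mu^{q+1}(\dd\bu).
\]
The uniform distribution $\bar\sigma$ has $m_q(\bar\sigma)=A_{d,q}/(q!\,\omega_d^{q+1})$, see \cite[Theorem 8.2.3]{SW} and \cite{DT}. By \cite[Corollary 2.1]{DT}, the densities of the IPVT of $\Hd$ are
\[
D_{d,k}=\lim_{\lambda\downarrow0}D_{d,k}(\lambda)=\frac{q!}{q+1}\,(d-1)^q\,m_q(\bar\sigma).
\]
When $s_y(r)>0$, let $\mu_{y,r}(\dd u)=\theta_y(r,u)\,\sigma_y(\dd u)/s_y(r)$.

\begin{cor}[\textsc{Low-intensity limits}]\label{cor:low}
Let $y\in M$ and $\bar h=\limsup_{r\to\infty}s_y(r)/b_y(r)$. Then
\[
\limsup_{\lambda\downarrow0}D_k^M(y,\lambda)\leq\Big(\frac{\bar h}{d-1}\Big)^qD_{d,k}.
\]
If $s_y(r)/b_y(r)\to h\in(0,\infty)$ and $\mu_{y,r}\to\mu$ weakly as $r\to\infty$, then $D_k^M(y,\lambda)\to\frac{q!}{q+1}h^qm_q(\mu)$ as $\lambda\downarrow0$.
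\end{cor}

Ideal tessellations can also be treated directly. Let $\nu$ be a finite non-zero measure on a compact metric space $\Xi$, and let $h>0$. Let $(\xi,y)\mapsto f_\xi(y)$ be continuous on $\Xi\times M$, where each $f_\xi$ is $1$-Lipschitz and $\|\nabla f_\xi\|=1$ almost everywhere. Take a Poisson process on $\Xi\times\R$ with intensity measure $\nu(\dd\xi)\,e^{ht}\dd t$, and assign $y\in M$ to those of its points $(\xi,t)$ that minimize $f_\xi(y)+t$. Let $\Sk_k^*$ be the set of $y$ with at least $q+1$ minimizers.

The main example is a Cartan--Hadamard manifold, with $\Xi$ its boundary at infinity and $f_\xi$ the Busemann function vanishing at a fixed point $\origin$. For $M=\Hd$, uniform $\nu$ and $h=d-1$, this is the IPVT of \cite{IPVT}.

\begin{prop}[\textsc{Face volume densities of ideal tessellations}]\label{prop:ideal}
Put $\Phi(y)=\int e^{-hf_\xi(y)}\nu(\dd\xi)$. For almost every $y$, let $\mu_y$ be the law of $-\nabla f_\xi(y)$ when $\xi$ has law $e^{-hf_\xi(y)}\nu(\dd\xi)/\Phi(y)$. Then, for every Borel set $W\subset M$,
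\[
\EE\,\cH^k(\Sk_k^*\cap W)=\frac{q!}{q+1}\,h^q\int_Wm_q(\mu_y)\,\cH^d(\dd y)\leq\Big(\frac h{d-1}\Big)^qD_{d,k}\,\cH^d(W).
\]
\end{prop}

Now let $M$ be the universal cover of a closed manifold $N$, with volume entropy $h=\lim_{r\to\infty}r^{-1}\log b_y(r)$. If $N$ is negatively curved, we define the IPVT of $M$ by the above construction, with this $h$ and with $\nu$ the Patterson--Sullivan measure at $\origin$. Its mean $k$-volume density is $\bar D_k(N)=\EE\,\cH^k(\Sk_k^*\cap W)/\cH^d(W)$, where $W$ is a fundamental domain.

\begin{cor}[\textsc{Rigidity at intensity zero}]\label{cor:rigid}
Let $M$ be the universal cover of a closed manifold $N$, and fix $k\in\{0,\ldots,d-1\}$ and $y\in M$.
\begin{itemize}
\item[(i)] If $\Ric\geq-(d-1)$, then $\limsup_{\lambda\downarrow0}D_k^M(y,\lambda)\leq D_{d,k}$, with equality if and only if $M$ is isometric to $\Hd$.
\item[(ii)] If $N$ has negative sectional curvature, then $\bar D_k(N)\leq(h/(d-1))^qD_{d,k}$, with equality if and only if $N$ is locally symmetric.
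\end{itemize}
\end{cor}

The Cheeger constant $\Ch(N)$ of a closed manifold is the infimum of $\cH^{d-1}(\partial A)/\min\{\cH^d(A),\cH^d(N\setminus A)\}$ over smooth domains $A\subset N$.

\begin{cor}[\textsc{Cheeger constants of large manifolds}]\label{cor:cheeger}
Let $N_1,N_2,\ldots$ be closed connected $d$-manifolds with $\Ric\geq-(d-1)$ whose volumes tend to infinity. Then
\[
\limsup_{n\to\infty}\Ch(N_n)\leq D_{d,d-1}=\frac{\Gamma(\frac d2)\,\Gamma(d)}{\Gamma(\frac{d-1}2)\,\Gamma(d-\frac12)}<\frac{d-1}{\sqrt2}.
\]
\end{cor}

For hyperbolic surfaces this is the bound $2/\pi$ of \cite{BCP}. The classical inequalities of Cheeger and Cheng give $d-1$, see \cite{ChavelE}.

At high intensity the first correction involves only scalar curvature. For vertices this was discovered in \cite{CCE}.

\begin{cor}[\textsc{High-intensity expansion}]\label{cor:high}
Suppose that $D^M_k(y,\lambda_0)<\infty$ for some $\lambda_0>0$, and put $a=q+1-q/d$. Then, as $\lambda\to\infty$,
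\[
\frac{D_k^M(y,\lambda)}{D^0_{d,k}(\lambda)}=1-\frac{q\,\Scal(y)}{2d(d+2)}\,\frac{\Gamma(a+2/d)}{\Gamma(a)}\Big(\frac d{\lambda\omega_d}\Big)^{2/d}+O(\lambda^{-4/d}).
\]
\end{cor}

Finally, three natural strengthenings of our results are false.

\begin{prop}[\textsc{Limits of the comparison}]\label{prop:limits}
\leavevmode
\begin{itemize}
\item[(i)] For each $d\geq2$ there are a Cartan--Hadamard manifold $M$ with sectional curvature at most $-1$ and a $\lambda>0$ such that $D_k^M(\cdot,\lambda)<D_{d,k}(\lambda)$ on a non-empty open set, for all $k$.
\item[(ii)] For $d\geq4$, the ratio $D^M_{d-1}(y,\lambda)/D_{d,d-1}(\lambda)$ is unbounded over $\lambda>0$ and homogeneous manifolds $M$ with $\Scal\geq0$.
\item[(iii)] For each $d\geq2$ there are a simply connected $M$ with $\Ric\geq-(d-1)$, not isometric to $\Hd$, and a point $y$ such that $\lim_{\lambda\downarrow0}D_k^M(y,\lambda)=D_{d,k}$ for all $k$.
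\end{itemize}
\end{prop}

\section{Notation and preliminaries}

Closed and open balls are denoted by $B(y,r)$ and $B^\circ(y,r)$. We write $\dd y$ and $\dd\bx$ for Riemannian volume on $M$ and on its powers, and we work with completed measures. We use the multivariate Mecke equation \cite[Corollary 3.2.3]{SW} and the coarea formula for Lipschitz maps \cite[3.2.22]{Federer}.

The following Riemannian facts can be found in \cite[Chapter III]{Chavel}. The cut time $c$ is continuous, and for measurable $f\geq0$,
\[
\int_Mf(x)\,\dd x=\int_0^\infty\!\!\int_{S_yM}f(\exp_y(ru))\,\theta_y(r,u)\,\sigma_y(\dd u)\,\dd r.
\]
The set
\[
\cN=\{(y,x)\in M^2:\ x=y\text{ or $x$ is a cut point of $y$}\}
\]
is closed and has volume zero. Outside $\cN$ the distance is smooth. If $x=\exp_y(ru)$ with $0<r<c(y,u)$, then $\nabla_y\dist(y,x)=-u$, and $\nabla_x\dist(y,x)$ is a unit vector.

If $\Ric\geq(d-1)\kappa$, then $c\leq r_\kappa$, and the Bishop--Gromov theorem says that
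\begin{equation}\label{eq:BG}
s_y/s_\kappa\ \text{ is non-increasing and at most $1$ on }(0,r_\kappa).
\end{equation}
If moreover $b_y=b_\kappa$ on $(0,r_\kappa)$ for some $y$, then $M$ is isometric to $\Mk$.

We also need convex bodies in $\R^{d+1}$, possibly with empty interior, see \cite[Chapters 4, 5 and 7]{Schneider}. Let $H_K$ denote the support function, $\sV$ the mixed volume and $\sS$ the mixed area measure. We write $K[j]$ for $j$ copies of $K$. The mixed volume is symmetric, continuous, monotone and invariant under simultaneous orthogonal maps, and
\begin{equation}\label{eq:VS}
\sV(L,K_1,\ldots,K_d)=\frac1{d+1}\int H_L\,\dd\sS(K_1,\ldots,K_d;\cdot).
\end{equation}
Differences of support functions are dense among continuous functions on the sphere. It follows that $\sV$ and $\sS$ are linear in each argument under \emph{mixtures}, that is, under integrals of support functions. We use three further facts.
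\begin{itemize}
\item[(C1)] The mixed volume of $d+1$ segments $[-w_i,w_i]$ is a constant multiple of $|\det(w_0,\ldots,w_d)|$. The mixed area measure of $d$ segments is concentrated on the unit vectors orthogonal to all of them.
\item[(C2)] For every $(d-1)$-tuple $\cC$ of convex bodies, $\sV(K,L,\cC)^2\geq\sV(K,K,\cC)\,\sV(L,L,\cC)$. This is the Alexandrov--Fenchel inequality.
\item[(C3)] The restriction of $\sS(K_1,\ldots,K_d;\cdot)$ to an open subset of the sphere depends only on the restrictions of the $H_{K_i}$ to that subset.
\end{itemize}

\section{A Blaschke--Petkantschin--type formula in Riemannian manifolds}

For a tuple $\bx=(x_0,\ldots,x_j)$ of points of $M$, let
\[
L(\bx)=\{y\in M:\dist(y,x_0)=\ldots=\dist(y,x_j)\}.
\]
The next statement extends \cite[Proposition 4.1]{DT}.

\begin{prop}[\textsc{Riemannian Blaschke--Petkantschin formula}]\label{prop:BP}
For every Borel function $\Psi:M\times M^{q+1}\to[0,\infty]$,
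\begin{multline*}
\int_{M^{q+1}}\int_{L(\bx)}\Psi(y,\bx)\,\cH^k(\dd y)\,\dd\bx\\
=q!\int_M\int_0^\infty\!\!\int_{(S_yM)^{q+1}}\Psi\big(y,(\exp_y(ru_i))_{i=0}^q\big)\,\Delta_q(\bu)\prod_{i=0}^q\theta_y(r,u_i)\,\sigma_y^{q+1}(\dd\bu)\,\dd r\,\dd y .
\end{multline*}
\end{prop}

A cut locus can have dimension $d-1\geq k$, so a dimension count does not dispose of it. We first show that it is negligible for almost every tuple.

\begin{lemma}\label{lem:null}
\begin{itemize}
\item[(i)] For almost every $\bx\in M^{q+1}$, the set of $y\in L(\bx)$ such that $(y,x_i)\in\cN$ for some $i$ is $\cH^k$-null.
\item[(ii)] For almost every $\bx\in M^{q+2}$, the set $L(\bx)$ is $\cH^k$-null.
\end{itemize}
\end{lemma}

\begin{proof}
We may restrict $y$ and all $x_i$ to a compact ball $K=B(\origin,R)$. In (i) we may take $i=0$, by symmetry. Let $E(\bx)\subset K$ be the resulting set. Constants $C$ below depend only on $M$ and $K$.

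For $\eps\in(0,1)$ choose a maximal $\eps$-separated set $\{y_j\}$ in $K$. The balls $B(y_j,\eps)$ cover $K$. The balls $B^\circ(y_j,\eps/2)$ are disjoint and have volume at least $\eps^d/C$, so there are at most $C\eps^{-d}$ of them. Let $\cN_\eps$ be the closed $\eps$-neighbourhood of $\cN$ in $M^2$. If $B(y_j,\eps)$ meets $E(\bx)$, then
\begin{equation}\label{eq:active}
|\dist(y_j,x_i)-\dist(y_j,x_0)|\leq2\eps\quad\text{for all }i\geq1,
\end{equation}
and in case (i) also $(y_j,x_0)\in\cN_\eps$. Let $n_\eps(\bx)$ count the indices $j$ satisfying these conditions. By the definition of Hausdorff measure,
\[
\cH^k(E(\bx))\leq C\liminf_{\eps=1/n\to0}\eps^kn_\eps(\bx).
\]

The function $s_y(r)$ is bounded for $y\in K$ and $r\leq2R+2$. Given $j$ and $x_0$, condition \eqref{eq:active} therefore confines each of the other points to a set of volume at most $C\eps$. In case (ii) this gives
\[
\int_{K^{q+2}}\eps^kn_\eps(\bx)\,\dd\bx\leq C\eps^{k-d+q+1}=C\eps .
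\]
In case (i) it gives
\[
\int_{K^{q+1}}\eps^kn_\eps(\bx)\,\dd\bx\leq C\sum_j\eps^d\,\cH^d\{x_0\in K:(y_j,x_0)\in\cN_\eps\}\leq C\,\cH^{2d}\big(\cN_{2\eps}\cap B(\origin,R+1)^2\big).
\]
The last step uses the disjoint balls $B^\circ(y_j,\eps/2)$. The right-hand side tends to zero, because $\cN$ is closed and null. Fatou's lemma concludes the proof in both cases.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:BP}]
On the open set of $(y,\bx)$ with $(y,x_i)\notin\cN$ for all $i$, consider the smooth map
\[
F(y,\bx)=\big(\dist(y,x_i)-\dist(y,x_0)\big)_{i=1}^q ,
\]
and let $\mathcal I$ be its zero set. By Lemma~\ref{lem:null}(i), we may restrict the left-hand side to $(y,\bx)\in\mathcal I$.

At a point of $\mathcal I$ write $x_i=\exp_y(ru_i)$ with $r<c(y,u_i)$, and put $P=D_yF$ and $Q=D_\bx F$. The rows of $P$ are the vectors $u_0-u_i$. The matrix $QQ^*$ has diagonal entries $2$ and all other entries $1$. Hence
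\[
\det(PP^*)=(q!\,\Delta_q(\bu))^2,\qquad\det(QQ^*)=q+1 .
\]
In particular, $G=PP^*+QQ^*$ is invertible and $\mathcal I$ is a submanifold of codimension $q$. The orthogonal projection onto its tangent space is $I-(P,Q)^*G^{-1}(P,Q)$.

Let $J_1$ and $J_2$ be the normal Jacobians of the coordinate projections from $\mathcal I$ to $M$ and to $M^{q+1}$. Their squares are the determinants of the two diagonal blocks of this orthogonal projection. Thus
\[
J_2^2=\det(I-Q^*G^{-1}Q)=\det(I-G^{-1}QQ^*)=\frac{\det(PP^*)}{\det G},\qquad J_1^2=\frac{\det(QQ^*)}{\det G}>0 .
\]
We apply the coarea formula to both projections. With $\mathcal I_y=\{\bx:(y,\bx)\in\mathcal I\}$, the left-hand side of the proposition becomes
\[
\int_{\mathcal I}\Psi J_2\,\dd\cH^{d(q+1)+k}=\int_M\int_{\mathcal I_y}\Psi(y,\bx)\,\frac{q!\,\Delta_q(\bu)}{\sqrt{q+1}}\,\cH^{d(q+1)-q}(\dd\bx)\,\dd y .
\]

The map $(r,\bu)\mapsto(\exp_y(ru_i))_{i=0}^q$ is a diffeomorphism from $\{0<r<\min_ic(y,u_i)\}$ onto $\mathcal I_y$. Its $r$-derivative has length $\sqrt{q+1}$ and, by the Gauss lemma, is orthogonal to all angular derivatives. Its Jacobian is therefore $\sqrt{q+1}\prod_i\Jac_y(r,u_i)$. Substituting this proves the formula.
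\end{proof}

\section{Proofs of Theorems \ref{thm:formula} and \ref{thm:comparison}}

The angular integral in \eqref{eq:formula} is controlled by the following lemma. Its case $q=1$, including uniqueness, is a theorem of Bj\"orck \cite{Bjorck}, which we use. The extremal problem for larger $q$ is posed in \cite{Bilyk}, and we include a proof of the statement we need. It relies on the known relation between random determinants and zonoids \cite{Vitale}, applied to lift zonoids \cite{KM}.

\begin{lemma}\label{lem:simplex}
Let $1\leq q\leq d$. Every probability measure $\mu$ on $\mathbb S^{d-1}$ satisfies $m_q(\mu)\leq m_q(\bar\sigma)$, with equality only for $\mu=\bar\sigma$.
\end{lemma}

\begin{proof}
Write points of $\R^{d+1}$ as $(a,x)\in\R\times\R^d$. Let $Z_\mu$ be the $\mu$-mixture of the segments $[-(1,u),(1,u)]$, so that
\[
H_{Z_\mu}(a,x)=\int|a+\langle x,u\rangle|\,\mu(\dd u).
\]
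Let $\sB$ be the unit ball of $\{0\}\times\R^d$. It is a multiple of the $\bar\sigma$-mixture of the segments $[-(0,v),(0,v)]$. We have
\[
\big|\det\big((1,u_0),\ldots,(1,u_q),(0,v_1),\ldots,(0,v_k)\big)\big|=|\det(u_1-u_0,\ldots,u_q-u_0,v_1,\ldots,v_k)| .
\]
The mean of this over independent uniform $v_j$ is a positive constant times $\Delta_q(\bu)$. By (C1), there is $c_{d,q}>0$ such that
\begin{equation}\label{eq:mixed}
\sV(Z_{\mu_0},\ldots,Z_{\mu_q},\sB[k])=c_{d,q}\int\Delta_q\,\dd(\mu_0\otimes\cdots\otimes\mu_q)
\end{equation}
for all probability measures $\mu_0,\ldots,\mu_q$.

Put $K=Z_\mu$ and $Z=Z_{\bar\sigma}$. Call a body \emph{invariant} if it is preserved by $O(d)$ acting on $x$. The mixed volume of $[-(1,u),(1,u)]$ with $d$ invariant bodies does not depend on $u$. Therefore
\begin{equation}\label{eq:average}
\sV(K,Z,\cC)=\sV(Z,Z,\cC)\quad\text{for every $(d-1)$-tuple $\cC$ of invariant bodies.}
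\end{equation}

\emph{The inequality.} We may assume that $m_q(\mu)>0$. Let $V_j=\sV(K[j],Z[q+1-j],\sB[k])$ for $0\leq j\leq q+1$. All $V_j$ are positive by \eqref{eq:mixed}, since $\Delta_q$ is continuous and $\bar\sigma$ has full support. By (C2) the ratios $V_{j+1}/V_j$ are non-increasing, and $V_1=V_0$ by \eqref{eq:average}. Hence $V_{q+1}\leq V_2\leq V_0$, which gives the inequality.

\emph{The equality case.} Suppose that $V_{q+1}=V_0$, so that $V_2=V_0$. For a tuple $\cC$ of invariant bodies, put
\[
\delta(\cC)=\sV(Z,Z,\cC)-\sV(K,K,\cC).
\]
Then $\delta(\cC)\geq0$. This follows from (C2) and \eqref{eq:average} if $\sV(Z,Z,\cC)>0$. Otherwise both terms vanish, because $K$ lies in a dilate of $Z$.

Let $C_t$ be the double cone with support function $\max\{|a|,t\|x\|\}$. Let $T$ be the modulus of one coordinate of a uniform point on $\mathbb S^{d-1}$; its law has support $[0,1]$. Since $|a+b|+|a-b|=2\max\{|a|,|b|\}$, we have $H_Z=\EE H_{C_T}$. With independent copies $T_i$ of $T$,
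\[
0=V_0-V_2=\EE\,\delta(C_{T_1},\ldots,C_{T_{q-1}},\sB[k]).
\]
By non-negativity and continuity, $\delta(\cC)=0$ for $\cC=(C_1[q-1],\sB[k])$. We fix this tuple.

Now $\sV(K,K,\cC)=\sV(K,Z,\cC)=\sV(Z,Z,\cC)$, and this number is positive because $\sB\subset C_1$. For any convex body $L$, apply (C2) to $K+tL$ and $Z$ and compare first-order terms as $t\downarrow0$. This gives $\sV(L,Z,\cC)\geq\sV(L,K,\cC)$. Exchanging $K$ and $Z$ gives the opposite inequality. By \eqref{eq:VS}, it follows that $\sS(K,\cC;\cdot)=\sS(Z,\cC;\cdot)$.

On the open set $U=\{|a|<\|x\|\}$, the support functions of $C_1$ and $\sB$ agree. By (C3), the measures $\sS(K,\sB[d-1];\cdot)$ and $\sS(Z,\sB[d-1];\cdot)$ therefore agree on $U$. Both are concentrated on $U$. Indeed, by (C1), they are mixtures of measures carried by the unit vectors $(a,x)$ orthogonal to $(1,u),(0,v_1),\ldots,(0,v_{d-1})$, with independent uniform $v_j$. Almost surely such an $x$ is not a multiple of $u$, and then $|a|=|\langle x,u\rangle|<\|x\|$.

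So the two measures coincide. Integrating $H_K$ and using \eqref{eq:average}, we obtain
\[
\sV(K,K,\sB[d-1])=\sV(K,Z,\sB[d-1])=\sV(Z,Z,\sB[d-1]).
\]
By \eqref{eq:mixed} this means $m_1(\mu)=m_1(\bar\sigma)$, and Bj\"orck's theorem gives $\mu=\bar\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
The skeleton $\Sk_k$ is the union, over $(q+1)$-tuples $\bx$ of distinct points of $\eta_\lambda$, of the closed sets
\[
F_\bx=\{y\in L(\bx):\eta_\lambda\cap B^\circ(y,\dist(y,x_0))=\emptyset\}.
\]
Two of these sets that come from different unordered tuples meet only in points equidistant from $q+2$ nuclei. By Lemma~\ref{lem:null}(ii) and the Mecke equation, such points almost surely form an $\cH^k$-null set. Hence, almost surely,
\[
\cH^k(\Sk_k\cap W)=\frac1{(q+1)!}\sum_{\bx}\cH^k(F_\bx\cap W),
\]
where the sum is over ordered tuples. For $y\in L(\bx)$, none of the $x_i$ lies in the open ball defining $F_\bx$. The Mecke equation therefore gives
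\[
\EE\,\cH^k(\Sk_k\cap W)=\frac{\lambda^{q+1}}{(q+1)!}\int_{M^{q+1}}\int_{L(\bx)\cap W}e^{-\lambda b_y(\dist(y,x_0))}\,\cH^k(\dd y)\,\dd\bx ,
\]
and Proposition~\ref{prop:BP} yields \eqref{eq:formula}.

We can rewrite \eqref{eq:formula} as
\begin{equation}\label{eq:factor}
D_k^M(y,\lambda)=\frac{\lambda^{q+1}}{q+1}\int_{\{s_y>0\}}e^{-\lambda b_y(r)}s_y(r)^{q+1}m_q(\mu_{y,r})\,\dd r .
\end{equation}
Lemma~\ref{lem:simplex} now gives \eqref{eq:radial}. If the bound is finite, equality holds exactly when, for almost every $r$, the function $\theta_y(r,\cdot)$ is almost everywhere constant. In that case the continuous function $c(y,\cdot)$ is constant. Otherwise, for an interval of radii, $\theta_y(r,\cdot)$ would vanish on one non-empty open set and be positive on another. Continuity of $\Jac_y$ then shows that $M$ is harmonic about $y$. The converse is immediate.
\end{proof}

The next proof compares geodesic spheres that enclose equal volumes, as in Morgan and Johnson \cite{MJ}, and keeps track of the loss.

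\begin{proof}[Proof of Theorem~\ref{thm:comparison}]
Put $g=s_\kappa/b_\kappa$ on $(0,r_\kappa)$. Since $s_\kappa'/s_\kappa$ is strictly decreasing,
\[
\frac{s_\kappa'(r)}{s_\kappa(r)}\,b_\kappa(r)<\int_0^rs_\kappa'(t)\,\dd t=s_\kappa(r),
\]
so $g'<0$. From \eqref{eq:BG} we get $b_\kappa\geq b_y\geq(s_y/s_\kappa)\,b_\kappa$, and in particular
\begin{equation}\label{eq:sb}
s_y\leq g\,b_y .
\end{equation}

The function $s_y$ is positive exactly on $(0,r_y)$, where $r_y=\sup_uc(y,u)\leq r_\kappa$. On this interval define $\rho(r)\leq r$ by $b_\kappa(\rho(r))=b_y(r)$. The function $\rho$ is strictly increasing and locally Lipschitz. Define $\varphi$ on $(0,r_\kappa)$ by
\[
\varphi(\rho(r))=\frac{s_y(r)}{s_\kappa(\rho(r))},
\]
and by $\varphi=0$ outside the range of $\rho$. Then $\rho'=\varphi\circ\rho$ almost everywhere, and \eqref{eq:sb} gives
\begin{equation}\label{eq:phi}
\varphi(\rho(r))\leq\frac{g(r)}{g(\rho(r))}\leq1 .
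\end{equation}
The substitution $t=\rho(r)$ yields
\begin{equation}\label{eq:subst}
\int_0^\infty e^{-\lambda b_y(r)}s_y(r)^{q+1}\,\dd r=\int_0^{r_\kappa}e^{-\lambda b_\kappa(t)}s_\kappa(t)^{q+1}\varphi(t)^q\,\dd t .
\end{equation}
Let $\pi_\lambda$ be the probability measure on $(0,r_\kappa)$ with density proportional to $e^{-\lambda b_\kappa}s_\kappa^{q+1}$. By \eqref{eq:radial}, \eqref{eq:phi} and \eqref{eq:subst},
\begin{equation}\label{eq:deficit}
1-\frac{D_k^M(y,\lambda)}{D^\kappa_{d,k}(\lambda)}\geq\int(1-\varphi^q)\,\dd\pi_\lambda\geq\int(1-\varphi)\,\dd\pi_\lambda\geq0 .
\end{equation}
This proves \eqref{eq:comparison}.

For \eqref{eq:stability}, define $\delta\in[0,R]$ by $b_\kappa(R-\delta)=b_y(R)$. Fix $\ell\in(0,R]$ with $R+2\ell<r_\kappa$. Let $t\in[R,R+\ell]$ with $\varphi(t)>0$, and write $t=\rho(r)$. Then $R\leq t\leq r<r_y$. Since $\rho'\leq1$, the function $r-\rho(r)$ is non-decreasing, so
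\[
r\geq t+\delta\geq t+\ell\delta/R .
\]
The derivative $g'$ is continuous and negative on $[R,R+2\ell]$. Thus \eqref{eq:phi} gives
\[
\varphi(t)\leq\frac{g(t+\ell\delta/R)}{g(t)}\leq1-c_1\delta ,
\]
where $c_1\in(0,1/R]$ depends only on $d$, $\kappa$ and $R$. The bound $\varphi(t)\leq1-c_1\delta$ also holds when $\varphi(t)=0$. The left-hand side of \eqref{eq:deficit} is therefore at least $c_1\delta\,\pi_\lambda([R,R+\ell])$. Since $b_\kappa(R)-b_y(R)\leq\delta\max_{[0,R]}s_\kappa$, this proves \eqref{eq:stability}.

If equality holds in \eqref{eq:comparison}, then \eqref{eq:stability} gives $b_y=b_\kappa$ on $(0,r_\kappa)$. Hence $M$ is isometric to $\Mk$.
\end{proof}

\section{Proofs of the applications}

\begin{proof}[Proof of Corollary~\ref{cor:low}]
For fixed $r_0>0$, the radii $r\leq r_0$ contribute $O(\lambda^{q+1})$ to \eqref{eq:factor}. After the substitution $w=\lambda b_y(r)$, the remaining part is
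\[
\frac1{q+1}\int_{\lambda b_y(r_0)}^{\lambda\cH^d(M)}e^{-w}w^q\Big(\frac{s_y(r)}{b_y(r)}\Big)^qm_q(\mu_{y,r})\,\dd w .
\]
Let $\lambda\downarrow0$ and then $r_0\to\infty$. Lemma~\ref{lem:simplex} gives the first claim. Under the assumptions of the second claim, $M$ has infinite volume and $(s_y/b_y)^qm_q(\mu_{y,r})\to h^qm_q(\mu)$, which gives the stated limit.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ideal}]
Only finitely many points of the process have $t$ below a given level, so minimizers exist. For $\xi_0,\ldots,\xi_j\in\Xi$, consider the Lipschitz map $G=(f_{\xi_0}-f_{\xi_i})_{i=1}^j$. The functions $f_{\xi_i}+t_i$ agree precisely on $G^{-1}(a)$, where $a_i=t_i-t_0$.

For $j=q+1$, Eilenberg's inequality \cite[2.10.25]{Federer} bounds $\int\cH^k(G^{-1}(a))\,\dd a$ by a multiple of $\cH^{d+1}(M)=0$. By the Mecke equation, the points with at least $q+2$ minimizers almost surely form an $\cH^k$-null set.

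Now take $j=q$. The mean number of points with $f_\xi(y)+t<r$ is $\Phi(y)e^{hr}/h$. As in the proof of Theorem~\ref{thm:formula}, the quantity $(q+1)!\,\EE\,\cH^k(\Sk_k^*\cap W)$ equals
\[
\int_{\Xi^{q+1}}\int_\R\int_{\R^q}\int_{G^{-1}(a)\cap W}\exp\Big\{h\sum_{i=0}^qt_i-\frac{\Phi(y)}h\,e^{h(f_{\xi_0}(y)+t_0)}\Big\}\,\cH^k(\dd y)\,\dd a\,\dd t_0\,\dd\nu^{q+1}.
\]
Apply the coarea formula to $G$, whose Jacobian is $q!\,\Delta_q(\nabla f_{\xi_0},\ldots,\nabla f_{\xi_q})$. Then substitute $r=t_0+f_{\xi_0}(y)$, so that $t_i=r-f_{\xi_i}(y)$ for all $i$. The expression becomes
\[
q!\int_W\Phi(y)^{q+1}m_q(\mu_y)\int_\R\exp\Big\{h(q+1)r-\frac{\Phi(y)}h\,e^{hr}\Big\}\,\dd r\,\dd y .
\]
The inner integral is $q!\,h^q\,\Phi(y)^{-(q+1)}$. This proves the identity, and Lemma~\ref{lem:simplex} gives the inequality.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rigid}]
(i) The inequality follows from Theorem~\ref{thm:comparison}, and $\Hd$ attains it. Suppose that equality holds. By Corollary~\ref{cor:low} and \eqref{eq:sb}, there are radii $r_n\to\infty$ with $s_y(r_n)/b_y(r_n)\to d-1$. For fixed $T>0$, \eqref{eq:BG} gives
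\[
1-\frac{b_y(r_n-T)}{b_y(r_n)}\geq\frac{s_y(r_n)}{b_y(r_n)}\cdot\frac{b_{-1}(r_n)-b_{-1}(r_n-T)}{s_{-1}(r_n)}\longrightarrow1-e^{-(d-1)T}.
\]
Hence $\liminf_nb_y(r_n)/b_y(r_n-T)\geq e^{(d-1)T}$.

On the other hand, take a maximal $1$-separated set in $B(y,r)$, where $r\geq1$. Since $N$ is compact, the volumes of balls of radius $1/2$ in $M$ are bounded below. So the set has at most $C'b_y(r+1)\leq Cb_y(r)$ points, where we used \eqref{eq:BG}. The balls of radius $T+1$ about these points cover $B(y,r+T)$. A deck transformation moves each of them into $B(y,T+1+\operatorname{diam}N)$. Thus
\[
b_y(r+T)\leq C\,b_y(r)\,b_y(T+1+\operatorname{diam}N),
\]
with $C$ independent of $r$ and $T$.

It follows that $b_y(T+1+\operatorname{diam}N)\geq e^{(d-1)T}/C$ for all $T$, so the volume entropy is $d-1$. By the theorem of Ledrappier and Wang \cite{LW}, a closed manifold with $\Ric\geq-(d-1)$ and volume entropy $d-1$ is hyperbolic.

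(ii) The inequality is Proposition~\ref{prop:ideal}. By Lemma~\ref{lem:simplex} and continuity, equality holds if and only if $\mu_y$ is uniform for every $y$. This is the case if $N$ is locally symmetric, since the Patterson--Sullivan measures are then the visual measures.

For the converse we use a standard argument, compare \cite{Ledrappier}. If all $\mu_y$ are uniform, then $\nabla\log\Phi(y)=h\int u\,\mu_y(\dd u)=0$, so $\Phi$ is constant. Identify $M\times\Xi$ with the unit tangent bundle by $(y,\xi)\mapsto-\nabla f_\xi(y)$. The Liouville measure is then a multiple of $e^{-hf_\xi(y)}\,\dd y\,\nu(\dd\xi)$. It is invariant under the geodesic flow, which fixes $\xi$ and moves $y$ along $-\nabla f_\xi$. Hence $\operatorname{div}(e^{-hf_\xi}\nabla f_\xi)=0$, that is, $\operatorname{div}\nabla f_\xi=h$, for $\nu$-almost every $\xi$.

The measure $\nu$ has full support and $f_\xi$ depends continuously on $\xi$, so this holds for all $\xi$. All horospheres thus have the same constant mean curvature. A closed negatively curved manifold with this property is locally symmetric, by the combined results of \cite{FL,BFL,BCG}.
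\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cheeger}]
We combine the random colouring of \cite{BCP} with exponentially shifted distances, a device used for graph partitions in \cite{MPX}. The shifts keep points close to their nuclei even where the manifold is collapsed.

Let $N$ be closed, with $\Ric\geq-(d-1)$ and volume $v$, and fix $h>d-1$. Apply Proposition~\ref{prop:ideal} with $M=\Xi=N$, $\nu=\cH^d$ and $f_\xi=\dist(\cdot,\xi)$. Colour the cells black or white by independent fair coins, and let $A$ be the union of the black cells. Up to an $\cH^{d-1}$-null set, each point of $\partial A$ has exactly two minimizers, and they have different colours. Hence
\[
\EE\,\cH^{d-1}(\partial A)\leq\frac v2\cdot\frac h{d-1}\,D_{d,d-1}.
\]

By the Mecke equation, the location $\xi(y)$ of the minimizer at $y$ has density $e^{-h\dist(y,\cdot)}/\Phi(y)$. So \eqref{eq:BG} gives
\[
\PP\big(\dist(y,\xi(y))>R\big)\leq\eps(R):=\frac{\int_R^\infty e^{-hr}s_{-1}(r)\,\dd r}{\int_0^\infty e^{-hr}s_{-1}(r)\,\dd r},
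\]
and $\eps(R)\to0$ as $R\to\infty$. Two points more than $2R$ apart lie in the same cell with probability at most $2\eps(R)$. Therefore $\cH^d(A)$ has mean $v/2$ and variance at most $\frac14(2\eps(R)v^2+b_{-1}(2R)v)$.

By smooth approximation, the inequality defining $\Ch(N)$ extends to sets of finite perimeter, and the perimeter of $A$ is at most $\cH^{d-1}(\partial A)$. Thus
\[
\cH^{d-1}(\partial A)\geq\Ch(N)\big(v/2-|\cH^d(A)-v/2|\big).
\]
Taking expectations, we find
\[
\Ch(N)\Big(1-\sqrt{2\eps(R)+b_{-1}(2R)/v}\,\Big)\leq\frac h{d-1}\,D_{d,d-1}.
\]
Let $v\to\infty$, then $R\to\infty$, and then $h\downarrow d-1$. The value of $D_{d,d-1}$ is given in \cite{IPVT,DT}. It is less than $(d-1)/\sqrt2$ because $m_1(\bar\sigma)<\sqrt2$, by Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:high}]
Fix a small $r_0>0$. For $\lambda\geq\lambda_0$, the radii $r>r_0$ contribute at most
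\[
(\lambda/\lambda_0)^{q+1}e^{-(\lambda-\lambda_0)b_y(r_0)}D_k^M(y,\lambda_0)
\]
to \eqref{eq:factor}, which is exponentially small.

For $r\leq r_0$, the density of $\mu_{y,r}$ with respect to $\bar\sigma$ is $1+e_r$, where $e_r=O(r^2)$ has mean zero. The integral of $\Delta_q$ over $q$ uniform vertices does not depend on the remaining vertex. The terms linear in $e_r$ therefore vanish, and $m_q(\mu_{y,r})=m_q(\bar\sigma)+O(r^4)$.

Now make the substitution of \eqref{eq:subst} with $\kappa=0$, which needs no curvature assumption. The standard expansions
\[
\frac{s_y(r)}{s_0(r)}=1-\frac{\Scal(y)}{6d}r^2+O(r^4),\qquad\frac{b_y(r)}{b_0(r)}=1-\frac{\Scal(y)}{6(d+2)}r^2+O(r^4)
\]
give
\[
\varphi(t)^q=1-\frac{q\,\Scal(y)}{2d(d+2)}\,t^2+O(t^4).
\]
Under $\pi_\lambda$, the variable $\lambda\omega_dt^d/d$ has the Gamma distribution with shape $a$. Integration gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:limits}]
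(i) Use polar coordinates $(p,\phi)$ in the plane. Let $\chi\geq0$ be a smooth non-zero function supported in $\{1<p<2,\ |\phi|<1\}$. Let $f$ solve $\partial_p^2f=(1+\chi)f$, with $f=0$ and $\partial_pf=1$ at $p=0$. The metric $\dd p^2+f^2\dd\phi^2$ is complete and has curvature $-1-\chi$. The function $w=f/\sinh p$ is bounded, and it is non-decreasing in $p$ by Sturm comparison. It equals $1$ for $|\phi|\geq1$. It exceeds $1$ for $p\geq2$ and $\phi$ in some open interval.

Apply $d-2$ times the operation that replaces $(M',g')$ by $(\R\times M',\dd t^2+\cosh^2t\,g')$, and call the result $M$. At each step, the sectional curvatures are convex combinations of $-1$ and $(K'-\sinh^2t)/\cosh^2t$, where $K'$ is a sectional curvature of $M'$. So $M$ is a Cartan--Hadamard manifold whose curvature is bounded below and at most $-1$.

For $\chi=0$ the construction gives $\Hd$. In general, the metric of $M$ exceeds the hyperbolic metric by a non-negative multiple of $\dd\phi^2$, and the ratio of the volume elements is $w$. Let $y$ be the origin. Along hyperbolic rays from $y$, the angle $\phi$ is constant and $p$ is non-decreasing. These rays therefore remain unit-speed minimizing geodesics of $M$, and
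\[
\theta_y(r,u)=w(\exp_y(ru))\sinh^{d-1}r .
\]
As $r\to\infty$, the first factor increases to a bounded function of $u$. This function equals $1$ on one non-empty open set of directions and exceeds $1$ on another. Hence $s_y/b_y\to d-1$ and $\mu_{y,r}\to\mu\neq\bar\sigma$.

By Corollary~\ref{cor:low} and Lemma~\ref{lem:simplex}, $D_k^M(y,\lambda)<D_{d,k}(\lambda)$ for all $k$ and all small $\lambda$. The curvature bounds allow dominated convergence in \eqref{eq:formula}, so $D_k^M(\cdot,\lambda)$ is continuous. The inequality thus persists near $y$.

(ii) Let $M$ be $\HH^2\times\mathbb S^{d-2}$ with all distances divided by $\alpha>0$. Its scalar curvature is $\alpha^2((d-2)(d-3)-2)\geq0$. Since the second factor is compact, $s_y(r)$ is asymptotic to a multiple of $e^{\alpha r}$, and $\mu_{y,r}$ converges to the uniform law on the unit circle tangent to $\HH^2$. The mean chord length of that circle is $4/\pi$. By Corollary~\ref{cor:low}, the ratio tends to $2\alpha/(\pi D_{d,d-1})$ as $\lambda\downarrow0$, and $\alpha$ is arbitrary.

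(iii) Take the metric $\dd r^2+f(r)^2g_{\mathbb S^{d-1}}$ on $\R^d$, where $f''=(1-\chi)f$, $f(0)=0$ and $f'(0)=1$. Here $\chi$ is smooth and non-zero, with values in $[0,1]$ and support in $(1,2)$. We have $(f'^2-f^2)'=-2\chi ff'\leq0$. Hence the sectional curvatures $-f''/f$ and $(1-f'^2)/f^2$ are at least $-1$, and the first is not identically $-1$. The manifold is harmonic about the origin $y$, and $f$ is asymptotic to a positive multiple of $e^r$. Corollary~\ref{cor:low} gives the limit $D_{d,k}$.
\end{proof}

\end{document}
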